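# A superpolynomial lower bound in the toral rank conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Halperin's toral rank conjecture predicts that a space with an almost free action of an $r$-torus has total rational Betti number at least $2^r$. The general lower bounds known so far are linear in $r$. We prove the lower bound $\exp(2\sqrt r)/(4r)$, with no formality, ellipticity or dimension hypothesis. It follows from a rank inequality for complexes over local rings. The same inequality gives superpolynomial bounds for finite free complexes, matrix factorizations, Lie algebra cohomology, and free actions of $(\mathbb Z/p)^r$, uniformly in $p$.

## 1. Introduction

Halperin [Ha] conjectured that if an $r$-dimensional torus acts almost freely on a finite complex $X$, then $\dim H^*(X;\mathbb Q)\ge 2^r$.

### Previous results

Allday and Puppe proved the bound $2r$, and $2(r+1)$ for $r\geq 3$ (see [AP]). Amann [Am] improved this to $2(r+\lfloor r/3\rfloor)$. To our knowledge, no general superlinear bound was known. Zoller [Z] used Boij–Söderberg theory to give bounds that also depend on the dimension and the low-degree cohomology of $X$. Amann and Zoller [AZ] deduced the full conjecture from Walker's total rank theorem [W] under formality hypotheses on the action.

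The Hirsch–Brown model turns the conjecture into a question about the rank of a free complex with finite length homology over a ring of dimension $r$. Iyengar and Walker [IW] showed that such a complex can have rank less than $2^r$ when the characteristic is not $2$. They asked whether some exponential bound survives. VandeBogert [V] recently proved the bound $2^r$ over regular rings of characteristic $2$, and with it Carlsson's conjecture for $(\mathbb Z/2)^r$. This does not bound rational Betti numbers, and in characteristic zero the general algebraic bounds have also remained linear (see [ABI]).

### New results

Let $T_r$ be the Chebyshev polynomial, defined by $T_r(\cos\theta)=\cos r\theta$. For $r\ge1$ put
$$\Theta(r)=\frac{T_r(1+2/r)-1}{r}.$$
We will see that
$$\Theta(r)\ \ge\ \frac{\exp(2\sqrt r)}{4r},\qquad \Theta(r)\sim\frac{\exp(2\sqrt r)}{2r}. \tag{1}$$

**Theorem A.** *Let a torus act on a path-connected compact Hausdorff space $X$ so that every orbit has dimension at least $r\geq 1$. Then*
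$$\dim H^*(X;\mathbb Q)\ \ge\ \Theta(r)\ \ge\ \frac{\exp(2\sqrt r)}{4r}.$$
*In particular this holds for every almost free action of an $r$-torus.*

Cohomology is singular cohomology. Thus a space with total Betti number $\beta$ has toral rank at most $(\frac14+o(1))(\ln\beta)^2$. The conjecture predicts $\log_2\beta$, and the previous bound was about $3\beta/8$. For $r=100$, Theorem A gives more than two million, where the previous bound gives $266$.

Theorem A follows from an algebraic statement. A *periodic complex* over a commutative ring $R$ is a finite free $\mathbb Z/2$-graded module $A=A_0\oplus A_1$ with an odd endomorphism $d$ such that $d^2=0$. We call it *multiplicative* if there are a cycle $u\in A_0$ and an even chain map $\mu\colon A\otimes_R A\to A$ such that $\mu(u\otimes -)$ is homotopic to the identity. Neither associativity nor commutativity is required.

**Theorem B.** *Let $(R,\mathfrak m,k)$ be a Noetherian local ring containing a field, with $\dim R\ge r\ge1$. If $A$ is a multiplicative periodic complex whose homology is nonzero and of finite length, then*
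$$\operatorname{rank}A\ \ge\ \dim_kH(A\otimes_Rk)\ \ge\ \Theta(r).$$
*If $R$ does not contain a field, the same holds provided $\dim R\ge r+1$.*

**Corollary C.** *Let $r\ge 1$.*

1. *Let $R$ be as in Theorem B. Every bounded complex of finite free $R$-modules with nonzero homology of finite length has total rank at least $\sqrt{\Theta(r)}$.*
2. *Let $(Q,\mathfrak n)$ be a regular local ring containing a field, and let $0\ne w\in\mathfrak n$. Suppose the singular locus of $Q/(w)$ has codimension at least $r$ in $\operatorname{Spec}Q$. If $w$ has an $m\times m$ matrix factorization with $m\geq1$ and entries in $\mathfrak n$, then $m\ge\frac12\sqrt{\Theta(r)}$.*
3. *For every prime $p$ and every nonempty finite free $(\mathbb Z/p)^r$-CW complex $X$, we have $\dim H_*(X;\mathbb F_p)\ge\frac12\sqrt{\Theta(r)}$.*
4. *If $\mathfrak g$ is a finite-dimensional Lie algebra over a field and its centre has dimension $r$, then $\dim H^*(\mathfrak g)\ge\Theta(r)$.*

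In (2), Buchweitz, Greuel and Schreyer [BGS] conjectured an exponential bound; see [Er] for the generic homogeneous case. In (3), VandeBogert and Walker have announced the bound $p^{r/(p-1)}$ for simplicial actions (see [V]). Their bound is stronger for small $p$, while ours is independent of $p$. For example, if $X$ in (3) is homotopy equivalent to a product of $s$ spheres, we get $r=O(s^2)$ with an absolute constant.

We do not prove an exponential bound. Halperin's conjecture and the question of Iyengar and Walker remain open.

### The method

After a blow-up, the homology of $A$ is annihilated by an exceptional divisor $E$, and the unit $u$ is annihilated by nothing smaller. We approximate $E$, up to scaling, by the divisor $D$ of a parameter ideal. For a line bundle $\mathcal G$ we then estimate the hypercohomology of $\mathcal G\otimes A$ in two ways. The multiples of $u$ give a lower bound. The rank of $A$ and the cohomology of twists of $\mathcal G$ along $D$ give an upper bound. On a finite cover, and in a Frobenius limit, both estimates become integrals of a polynomial whose roots we may choose.

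Several ingredients are borrowed. The cover $(\mathbb P^1)^n\to\mathbb P^n$ and its line bundles come from Eisenbud and Schreyer's construction of supernatural bundles [ES]. Testing complexes against such bundles is the principle of [ES, EE]. The Frobenius limit is in the spirit of lim Ulrich sequences [IMW]. The upper bound uses a Čech argument of Briançon–Skoda type. The use of Chebyshev polynomials resembles the bounds on multiple zeros of polynomials in [BEK].

## 2. Preliminaries

A *factorization* over $R$ is a finite free $\mathbb Z/2$-graded module $F$ with an odd endomorphism $d$ such that $d^2=w\cdot\mathrm{id}$ for some $w\in R$. Periodic complexes are the case $w=0$. It is *contractible* if $\mathrm{id}=dh+hd$ for some odd $h$. Over a local ring it is *minimal* if $dF\subset\mathfrak mF$.

By Gaussian elimination on unit entries, every factorization over a local ring is the direct sum of a minimal one and a contractible one. Multiplicativity of a periodic complex is preserved by base change and by homotopy equivalence.

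**Lemma 2.1.** *Let $A$ be a multiplicative periodic complex over $R$, and let $a\in R$. If $au$ is a boundary, then $a\cdot \mathrm{id}_A$ is null-homotopic. In particular $[u]$ and $H(A)$ have the same annihilator.*

*Proof.* If $au=dz$ with $z$ odd, then $h=\mu(z\otimes-)$ satisfies $dh+hd=a\,\mu(u\otimes-)$. The right side is homotopic to $a\cdot\mathrm{id}$. ∎

We use the following two known theorems.

**Hochster's finiteness theorem** ([Ho]; [BH, Theorem 8.4.1]). *Consider a finite system of polynomial equations with integer coefficients. Suppose it has a solution $(x_1,\dots,x_r,y_1,\dots,y_s)$ in a Noetherian local ring containing a field, with $x_1,\dots,x_r$ a system of parameters. Then it has such a solution in the localization, at a maximal ideal, of a finitely generated domain over a finite field.*

**Volume equals multiplicity** ([LM, Theorem 3.8]; [Cu]). *Let $(R,\mathfrak m)$ be the local ring of a closed point on an $r$-dimensional variety over an algebraically closed field $k$. Let $\mathfrak b_1,\mathfrak b_2,\dots$ be $\mathfrak m$-primary ideals with $\mathfrak b_s\mathfrak b_t\subset\mathfrak b_{s+t}$. Then the following limits exist and are equal:*
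$$\lim_{t\to\infty}\frac{r!\,\dim_k R/\mathfrak b_t}{t^r}=\lim_{t\to\infty}\frac{e(\mathfrak b_t)}{t^r}.$$
*Here $e(\cdot)$ is the Hilbert–Samuel multiplicity.*

We also need an elementary estimate. Let $k$ be algebraically closed and $\Pi=(\mathbb P^1_k)^n$, with $n\ge1$. For $g\in\mathbb Z^n$ write $\mathcal O(g)=\mathcal O(g_1,\dots,g_n)$ and $|g|=1+\max_j|g_j|$. Write $h^*=\sum_i \dim_k H^i$.

**Lemma 2.2.** *Let $C$ be a projective $k$-scheme of dimension $n$ and let $\psi\colon C\to\Pi$ be a morphism. If $\psi_*\mathcal O_C$ has generic rank $e$, then*
$$h^*(C,\psi^*\mathcal O(g))=e\prod_{j=1}^n|g_j|+O(|g|^{n-1}).$$

*Proof.* First let $\mathcal F$ be a coherent sheaf on $\Pi$ with support of dimension $s$. We claim that $h^*(\mathcal F(g))=O(|g|^s)$. This is clear for $s=0$. A general fibre $H_j$ of the $j$-th projection contains no associated point of $\mathcal F$. By the restriction sequence for $H_j$ and induction on $s$, changing $g_j$ by one changes $h^*(\mathcal F(g))$ by $O(|g|^{s-1})$. The claim follows.

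The map $\psi$ is finite over a dense open subset of $\Pi$, so $R^i\psi_*\mathcal O_C$ is a torsion sheaf for $i>0$. For some $b$ there is an injection $\mathcal O(-b,\dots,-b)^{\oplus e}\to\psi_*\mathcal O_C$ with torsion cokernel. The lemma now follows from the claim, the Leray spectral sequence, and the Künneth formula $h^*(\Pi,\mathcal O(g))=\prod_j|g_j+1|$. ∎

## 3. Reduction to an integral inequality

Let $R$ and $A$ be as in Theorem B. After removing a contractible summand we have:

> $(*)$ $A$ is nonzero, minimal and multiplicative, and a power of $\mathfrak m$ annihilates $[u]$.

We must show that $\operatorname{rank}A\ge\Theta(r)$.

Condition $(*)$ passes to nonzero quotients of $R$. If $R$ contains no field, we first divide by the residue characteristic, which lowers the dimension by at most one. We then divide by part of a system of parameters. So we may assume that $R$ contains a field and has dimension $r$.

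Choose a system of parameters $x_1,\dots,x_r$ annihilating $[u]$. For suitable $h,z_i,y_{a,i}$ and $t$, we have
$$d^2=0,\qquad du=0,\qquad d\mu=\mu\, d_{A\otimes A},\qquad \mu(u\otimes-)-\mathrm{id}=dh+hd,$$
$$x_iu=dz_i,\qquad a^t=\sum_i y_{a,i}x_i\quad\text{for each matrix entry $a$ of $d$}.$$
In homogeneous bases these are finitely many polynomial equations over $\mathbb Z$. Any solution in a local ring, with the $x_i$ a system of parameters, gives a complex of the same rank that satisfies $(*)$.

Apply Hochster's theorem. Then extend the finite field to its algebraic closure, pass to the normalization of an irreducible component, and localize at a point above the given one. The $x_i$ remain a system of parameters. We may therefore assume:

> $(**)$ $R$ is the local ring of a closed point on a normal $r$-dimensional variety over an algebraically closed field $k$ of characteristic $p>0$.

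By Lemma 2.1, $A$ is contractible at every nonmaximal prime. Hence $A_0$ and $A_1$ have the same rank $\rho\geq1$, and $d\colon A\to A$ has rank $\rho$ at every nonmaximal prime. As $\Theta(1)=2$, we may assume $r\ge2$. Put $n=r-1$.

**Proposition 3.1.** *Assume $(*)$ and $(**)$. Let $\gamma_1,\dots,\gamma_n\in(0,r)$ and $P(t)=\prod_{j=1}^n(\gamma_j-t)$. Then*
$$\int_{-1}^0P(t)\,dt\ \le\ \rho\int_0^r|P(t)|\,dt .$$

*Proof of Theorem B from the proposition.* Put $f(t)=T_r(1-2t/r)$. Its derivative has $n$ simple roots in $(0,r)$. Take these as the $\gamma_j$, so that $P$ is a positive multiple of $-f'$. On $[0,r]$ the function $f$ moves monotonically between $1$ and $-1$ exactly $r$ times. Hence
$$\int_0^r|f'|=2r,\qquad \int_{-1}^0(-f')=T_r(1+2/r)-1.$$
The proposition gives $\operatorname{rank}A=2\rho\ge\Theta(r)$. ∎

To check (1), put $z=r\operatorname{arsinh}(r^{-1/2})$. Then $T_r(1+2/r)=\cosh 2z$, so
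$$\Theta(r)=\frac{\exp(2z)\,(1-\exp(-2z))^2}{2r},\qquad \sqrt r-\frac1{6\sqrt r}\le z\le\sqrt r .$$
This gives the asymptotic formula. For $r\ge2$ we have $\exp(2z-2\sqrt r)>3/4$ and $(1-\exp(-2z))^2>3/4$, which gives the inequality. The case $r=1$ is immediate.

The next two sections prove Proposition 3.1.

## 4. Two divisors and a cover

### The annihilator divisor $E$

Let $I_j\subset R$ be the ideal of $j\times j$ minors of $d$, with $I_0=R$. The ideals $I_1,\dots,I_\rho$ are $\mathfrak m$-primary, and $I_{\rho+1}=0$. Let $Y_0\to\operatorname{Spec}R$ be the normalized blow-up of the product $I_1\cdots I_\rho$.

Over each local ring $\mathcal O$ of $Y_0$, separate changes of basis in source and target bring $d$ to the form
$$\operatorname{diag}(\delta_1,\dots,\delta_\rho,0,\dots,0),\qquad \delta_1\mid\delta_2\mid\dots\mid\delta_\rho\neq0. \tag{2}$$
Indeed, some entry $\delta_1$ generates the principal ideal $I_1\mathcal O$, and we use it to clear its row and column. The remaining block $d'$ satisfies $I_j\mathcal O=\delta_1I_{j-1}(d')$. Its ideals of minors are therefore principal, and we can repeat.

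Let $E$ be the effective Cartier divisor on $Y_0$ defined by
$$\mathcal O(-E)=(I_\rho\mathcal O)(I_{\rho-1}\mathcal O)^{-1}.$$
Its local equation is $\delta_\rho$, and
$$I_\rho\mathcal O\subset\mathcal O(-E)\subset\mathfrak m\mathcal O. \tag{3}$$

For a power $q$ of $p$, let $A^{(q)}$ be the base change of $A$ along the $q$-th power map of $R$. It has the same rank as $A$ and satisfies $(*)$. Its differential is obtained by raising the entries of $d$ to the $q$-th power. We still write $u$ for its unit. Pullbacks of divisors will be denoted by the same letter.

**Lemma 4.1.** *Let $Z\to Y_0$ be a morphism under which $E$ pulls back to an effective Cartier divisor. Let $\mathcal H$ be the homology sheaf of $\mathcal O_Z\otimes_RA^{(q)}$. Then $\mathcal H$ and its section $[u]$ both have annihilator $\mathcal O_Z(-qE)$.*

*Proof.* Work over a local ring $\mathcal O$ of $Z$. The $\delta_i$ are nonzerodivisors in $\mathcal O$, and the differential has the form (2) with entries $\delta_i^q$.

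By (3), the locus where $\delta_\rho$ is invertible lies over the punctured spectrum of $R$, so the complex is exact there. Thus every cycle becomes a boundary after multiplication by a power of $\delta_\rho$. Conversely, if $\delta_\rho^ta$ is a boundary, then $a$ is a cycle, because $\delta_\rho$ is a nonzerodivisor.

So the homology is the $\delta_\rho$-power torsion in the cokernel of the differential. This is $\bigoplus_i\mathcal O/(\delta_i^q)$, whose annihilator is $(\delta_\rho^q)$. Lemma 2.1 gives the statement for $[u]$. ∎

### Approximating $E$ by a parameter ideal

The line bundle $\mathcal O(-E)$ need not be globally generated. Consider the ideals
$$\mathfrak b_t=H^0(Y_0,\mathcal O(-tE))\subset R .$$
They satisfy $\mathfrak b_s\mathfrak b_t\subset\mathfrak b_{s+t}$. By (3), $\mathfrak b_t$ contains $I_\rho^t$ and lies in the integral closure of $\mathfrak m^t$. Hence it is $\mathfrak m$-primary and $e(\mathfrak b_t)\ge t^r$. Since volume equals multiplicity, there is a number $v>0$ with
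$$\dim_kR/\mathfrak b_t=\frac{v\,t^r}{r!}+o(t^r),\qquad e(\mathfrak b_t)=v\,t^r+o(t^r). \tag{4}$$

Fix $\varepsilon>0$. Choose $c$ so large that $e:=e(\mathfrak b_c)$ satisfies
$$e-vc^r\le\varepsilon e. \tag{5}$$
Since $k$ is infinite, $\mathfrak b_c$ has a reduction $\mathfrak a$ generated by $r$ elements. Then $e(\mathfrak a)=e$, so
$$\dim_kR/\mathfrak a^t=\frac{e\,t^r}{r!}+o(t^r). \tag{6}$$

Let $B$ be the blow-up of $\operatorname{Spec}R$ along $\mathfrak a$, with exceptional divisor $D$. The $r$ generators embed $B$ in $\mathbb P^n_R$, and $\mathcal O_B(1)=\mathcal O_B(-D)$.

Let $Y$ be the blow-up of $Y_0$ along $\mathfrak a\mathcal O_{Y_0}$. It maps birationally to both $B$ and $Y_0$. Since $\mathfrak a\subset\mathfrak b_c$ and $Y_0$ is normal, on $Y$ we have
$$D\ge cE,\qquad H^0(Y,\mathcal O(-tE))=\mathfrak b_t. \tag{7}$$

### The cover

Let $\nu\colon\Pi=(\mathbb P^1_k)^n\to\mathbb P_k^n$ send $n$ binary linear forms to their product. This map is finite and flat of degree $n!$, and $\nu^*\mathcal O(1)=\mathcal O(1,\dots,1)$. By the Künneth formula, no twist of $\nu_*\mathcal O_\Pi$ has intermediate cohomology. Horrocks' splitting criterion therefore gives integers $a_i$ with
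$$\nu_*\mathcal O_\Pi\cong\bigoplus_{i=1}^{n!}\mathcal O(-a_i). \tag{8}$$

Put
$$W=B\times_{\mathbb P^n_k}\Pi,\qquad Z=Y\times_{\mathbb P^n_k}\Pi .$$
The maps $W\to B$ and $Z\to Y$ are finite and flat, and there is a natural map $Z\to W$. The scheme $W$ is closed in $\Pi_R=\Pi\times_k\operatorname{Spec}R$. By flatness, $D$ pulls back to effective Cartier divisors $D_W$ and $D_Z$, and Lemma 4.1 applies to $Z$.

The divisor $D=\operatorname{Proj}\operatorname{gr}_{\mathfrak a}R$ on $B$ has dimension $n$ and degree $e(\mathfrak a)=e$ over $\mathbb P^n_k$. By the projection formula, its pullback to $Y$ has the same degree. By flat base change, $D_W$ and $D_Z$ have degree $e$ over $\Pi$. Lemma 2.2 gives
$$h^*(C,\mathcal O(g))=e\prod_j|g_j|+O(|g|^{n-1})\qquad\text{for } C=D_W\text{ and }C=D_Z. \tag{9}$$

Finally, $Z$ can be covered by $r$ affine open sets. To see this, embed $Z$ in a projective space over $R$. Its closed fibre has dimension $r-1$, so there are $r$ linear forms with no common zero on that fibre. By properness they have no common zero on $Z$. Their nonvanishing loci $U_1,\dots,U_r$ form the required cover.

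All these choices are now fixed. None of them depends on $q$.

## 5. Proof of Proposition 3.1

Let $q$ tend to infinity through powers of $p$. Put
$$N=\lceil q/c\rceil,\qquad g_j=\lfloor\gamma_jN\rfloor .$$
By (7), $ND\ge qE$ on $Y$ and on $Z$.

For $x\in\mathbb Z$, let $\mathcal G_x$ be the pullback of $\mathcal O(g_1+x,\dots,g_n+x)$ to $Z$ or to $W$. Then $\mathcal G_x=\mathcal G_0(-xD)$, so there are inclusions $\mathcal G_{x+1}\subset\mathcal G_x$ with quotient $\mathcal G_x|_D$.

For a coherent sheaf $\mathcal F$ on $Z$, form the alternating Čech complex of $\mathcal F\otimes_RA^{(q)}$ for the cover $U_1,\dots,U_r$. Its Čech degrees are $0,\dots,r-1$. Let
$$\mathbb H(\mathcal F)=\mathbb H_0(\mathcal F)\oplus\mathbb H_1(\mathcal F)$$
be the homology of its $\mathbb Z/2$-graded total complex. A short exact sequence of sheaves gives a six-term exact sequence for $\mathbb H$. We estimate $\dim_k\mathbb H_0(\mathcal G_0)$ from both sides.

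**Lemma 5.1 (upper bound).**
$$\dim_k\mathbb H_0(\mathcal G_0)\le\rho\, eN^r\int_0^r|P(t)|\,dt+o(N^r).$$

*Proof.* Filter the total complex for $\mathcal G_x$ by Čech degree. The intersections of the $U_i$ are affine. So the homology of each graded piece consists of sections of $\mathcal G_x\otimes\mathcal H$ over these intersections.

The inclusion $\mathcal G_x\subset\mathcal G_{x-N}$ is locally multiplication by an equation of $ND$. Since $ND\ge qE$, Lemma 4.1 shows that it induces zero on the homology of every graded piece. It therefore sends a class represented in Čech degrees $\ge i$ to a class represented in Čech degrees $\ge i+1$. Applying this $r$ times, we find that
$$\mathbb H(\mathcal G_0)\longrightarrow\mathbb H(\mathcal G_{-rN})$$
is zero.

Consequently $\mathbb H_1(\mathcal G_{-rN}/\mathcal G_0)$ surjects onto $\mathbb H_0(\mathcal G_0)$. Filtering the quotient sheaf gives
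$$\dim_k\mathbb H_0(\mathcal G_0)\le\sum_{x=1}^{rN}\dim_k\mathbb H_1(\mathcal G_{-x}|_{D_Z}).$$

For large $q$, the entries of the differential of $A^{(q)}$ lie in $\mathfrak m^q\subset\mathfrak a$, so they vanish on $D_Z$. Both graded parts of $A^{(q)}$ have rank $\rho$. Hence the $x$-th summand equals $\rho\,h^*(D_Z,\mathcal G_{-x})$. By (9), the sum is
$$\rho\, e\sum_{x=1}^{rN}\prod_j|g_j-x|+O(N^{r-1})=\rho\, eN^r\int_0^r|P(t)|\,dt+o(N^r).\qquad∎$$

**Lemma 5.2 (lower bound).**
$$\dim_k\mathbb H_0(\mathcal G_0)\ge eN^r\left(\int_{-1}^0P(t)\,dt-\varepsilon(r+1)^r\right)-o(N^r).$$

*Proof.* Put $\Gamma_x=H^0(W,\mathcal G_x)$. Pulling back to $Z$ and multiplying by the unit defines a map
$$\Gamma_0\longrightarrow\mathbb H_0(\mathcal G_0),\qquad s\longmapsto[s\otimes u].$$
Let $K\subset\Gamma_0$ consist of the sections whose pullback to $Z$ lies in $\mathcal G_0(-qE)$.

If $[s\otimes u]=0$, then $s\otimes u$ is a boundary on each $U_i$, so $s\in K$ by Lemma 4.1. Also $\Gamma_N\subset K$, since $ND\ge qE$. Therefore
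$$\dim_k\mathbb H_0(\mathcal G_0)\ \ge\ \dim_k\Gamma_0/\Gamma_N-\dim_kK/\Gamma_N. \tag{10}$$

*The first term.* Any fixed coherent sheaf on $\Pi_R$ has no higher cohomology after twisting by $\mathcal O(b_1,\dots,b_n)$ with all $b_j$ sufficiently large. This follows, as in Serre's vanishing theorem, by resolving the sheaf by sums of line bundles.

Apply this to $\mathcal O_W$. All $\gamma_j$ are positive, so for large $q$ and all $x\ge0$ the bundle $\mathcal G_x$ has no higher cohomology on $W$. It then has none on $D_W$ either. By (9),
$$\dim_k\Gamma_0/\Gamma_N=\sum_{x=0}^{N-1}h^*(D_W,\mathcal G_x)=eN^r\int_{-1}^0P(t)\,dt+o(N^r). \tag{11}$$

*The second term.* Put $m=rN$, so that $m\ge g_j$ for all $j$. The bundle $\mathcal O(m-g_1,\dots,m-g_n)$ on $\Pi$ is globally generated, and $k$ is infinite. So it has a section $\tau$ whose pullback vanishes at no associated point of $D_W$.

Multiplication by $\tau$ maps $\mathcal G_x$ to $\mathcal O_W(-(m+x)D)$, and it is injective after restriction to $D_W$. Hence it induces an injection
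$$\mathcal G_0/\mathcal G_N\hookrightarrow\mathcal O_W(-mD)/\mathcal O_W(-(m+N)D).$$
By (8), the direct image of $\mathcal O_W$ on $B$ is $\bigoplus_i\mathcal O_B(a_iD)$. Moreover $H^0(B,\mathcal O(-tD))=\mathfrak a^t$ for large $t$. For large $q$ we thus obtain an injection
$$\Gamma_0/\Gamma_N\hookrightarrow\bigoplus_{i=1}^{n!}\mathfrak a^{m-a_i}/\mathfrak a^{m-a_i+N}. \tag{12}$$

The direct image of $\mathcal O_Z$ on $Y$ has the compatible decomposition $\bigoplus_i\mathcal O_Y(a_iD)$. If $s\in K$, the pullback of $\tau s$ is a section of $\mathcal O_Z(-mD-qE)$. So its $i$-th component is an element of $R$ that lies in
$$H^0\bigl(Y,\mathcal O(-(m-a_i)D-qE)\bigr)\subset\mathfrak b_{c(m-a_i)+q},$$
where the inclusion follows from (7). The ideal on the right contains $\mathfrak a^{m-a_i+N}$, because $cN\ge q$. Therefore (12) gives
$$\dim_kK/\Gamma_N\le\sum_{i=1}^{n!}\Bigl(\dim_kR/\mathfrak a^{m-a_i+N}-\dim_kR/\mathfrak b_{c(m-a_i)+q}\Bigr).$$

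Now $m-a_i+N=(r+1)N+O(1)$ and $c(m-a_i)+q=c(r+1)N+O(1)$. By (4), (5) and (6),
$$\dim_kK/\Gamma_N\le\frac{n!}{r!}(r+1)^rN^r(e-vc^r)+o(N^r)\le\varepsilon e(r+1)^rN^r+o(N^r).$$
Together with (10) and (11), this proves the lemma. ∎

Combine the two lemmas, divide by $eN^r$, and let $q\to\infty$. We get
$$\int_{-1}^0P(t)\,dt-\varepsilon(r+1)^r\le\rho\int_0^r|P(t)|\,dt .$$
Since $\varepsilon>0$ was arbitrary, Proposition 3.1 follows. This completes the proof of Theorem B. ∎

## 6. Applications

### Proof of Theorem A

We may assume that $H^*(X;\mathbb Q)$ is finite-dimensional. Let $\mathbb T$ be the torus, and let $S=H^*(B\mathbb T;\mathbb Q)$, a polynomial ring on generators of degree $2$. A relative Sullivan model of the Borel fibration is a commutative differential graded $S$-algebra $C$ with $H(C)=H^*_{\mathbb T}(X;\mathbb Q)$.

We use three standard facts; see [AP], or [AZ, Appendix A and Lemma 5.2].

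* There is a quasi-isomorphism of differential graded $S$-modules $\varphi\colon M\to C$, where $M$ is minimal and free of rank $\dim H^*(X;\mathbb Q)$. This is the Hirsch–Brown model.
* Maps from a minimal differential graded $S$-module lift through quasi-isomorphisms up to homotopy, and the lift is unique up to homotopy.
* By the localization theorem, the codimension of the $S$-module $H^*_{\mathbb T}(X;\mathbb Q)$ is the least dimension of an orbit.

The module $M\otimes_SM$ is minimal. Hence the composite $M\otimes_SM\to C\otimes_SC\to C$ lifts up to homotopy to a map $\mu\colon M\otimes_SM\to M$. Choose a cycle $u\in M$ of degree zero with $[\varphi(u)]=1$. Then $\varphi\circ\mu(u\otimes-)$ is homotopic to $\varphi$. By uniqueness of lifts, $\mu(u\otimes-)$ is homotopic to the identity.

So $M$, with degrees reduced modulo $2$, is a multiplicative periodic complex. Let $\mathfrak p$ be a minimal prime of the support of $H(M)\neq0$. Then $\dim S_{\mathfrak p}\ge r$, and $H(M_{\mathfrak p})$ is nonzero of finite length. Theorem B gives
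$$\dim H^*(X;\mathbb Q)=\operatorname{rank}M_{\mathfrak p}\ge\Theta(r).\qquad∎$$

Compactness was used only for the localization theorem. For an action of an $r$-torus it can be replaced by the assumption that $H^*_{\mathbb T}(X;\mathbb Q)$ is finite-dimensional.

### Proof of Corollary C

For the first three parts we remove the multiplicative hypothesis, at the cost of a square root.

**Lemma 6.1.** *Let $R$ and $r$ be as in Theorem B. Let $F$ be a factorization that is not contractible, but is contractible at every nonmaximal prime. Then*
$$\operatorname{rank}F\ge\dim_kH(F\otimes_Rk)\ge\sqrt{\Theta(r)}.$$

*Proof.* The minimal part of $F$ is nonzero, so $d^2$ vanishes modulo $\mathfrak m$ and $F\otimes k$ is a complex.

Let $A=\operatorname{End}_R(F)$, with differential the graded commutator with $d$. This is a multiplicative periodic complex with unit $\mathrm{id}_F$. At any prime, the unit is a boundary exactly when $F$ is contractible there. By Lemma 2.1, $H(A)$ is nonzero of finite length. Since $H(A\otimes k)=\operatorname{End}_k(H(F\otimes k))$, Theorem B gives the claim. ∎

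**(1)** A bounded exact complex of free modules is contractible. Reduce degrees modulo $2$ and apply Lemma 6.1.

**(2)** The two matrices form a nonzero minimal factorization $F$ of rank $2m$, which is not contractible. Let $\mathfrak p$ be minimal among the primes at which $F$ is not contractible. The minimal part of $F_{\mathfrak p}$ is nonzero, so $w\in\mathfrak p^2Q_{\mathfrak p}$. Thus $\mathfrak p$ lies in the singular locus of $Q/(w)$, and $\dim Q_{\mathfrak p}\ge r$. Apply Lemma 6.1 to $F_{\mathfrak p}$.

**(3)** Let $k=\overline{\mathbb F}_p$, let $\sigma_1,\dots,\sigma_r$ generate $G=(\mathbb Z/p)^r$, and put $S=k[x_1,\dots,x_r]$. Let $(C,\partial)$ be the cellular chain complex of $X$ with coefficients in $S$. The element $y=\sum_ix_i(\sigma_i-1)$ of $S[G]$ satisfies $y^p=0$.

For an odd symbol $\theta$, define a periodic complex $F=C\oplus C\theta$ over $S$ by
$$d(a)=\partial a+(-1)^{|a|}(ya)\theta,\qquad d(a\theta)=(\partial a)\theta+(-1)^{|a|}y^{p-1}a .$$
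Its fibre at the origin has homology of dimension $2\dim H_*(X;\mathbb F_p)>0$.

At a nonzero point of $k^r$, the element $y$ becomes a nonzero linear combination of the $\sigma_i-1$. After a linear change of variables, $kG=k[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p)$ with $z_1=y$. Each cellular chain group is therefore free over $k[y]/(y^p)$. Filtering by cellular degree shows that this fibre of $F$ is exact.

So the minimal part of $F$ vanishes at every maximal ideal other than the origin. Every other prime is contained in such a maximal ideal, so $F$ is contractible away from the origin. Apply Lemma 6.1 at the origin.

**(4)** Let $k$ be the ground field and let $z_1,\dots,z_r$ be a basis of the centre. On $A=k[x_1,\dots,x_r]\otimes\Lambda\mathfrak g^*$ consider the derivation
$$d=d_{\mathfrak g}+\sum_ix_i\,\iota_{z_i}.$$
Here $d_{\mathfrak g}$ is the Chevalley–Eilenberg differential and $\iota$ is contraction. Cartan's formula and the centrality of the $z_i$ give $d^2=0$.

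Choose $\xi_i\in\mathfrak g^*$ with $\xi_i(z_j)=\delta_{ij}$. Then $d\xi_i=x_i+d_{\mathfrak g}\xi_i$. Since $d_{\mathfrak g}\xi_i$ is nilpotent, each $x_i$ is nilpotent in the algebra $H(A)$. So $H(A)$ is supported at the origin. The fibre of $A$ there has homology $H^*(\mathfrak g)\neq0$. Hence $A$ is not contractible at the origin, and $H(A)\neq0$ by Lemma 2.1. Apply Theorem B at the origin. ∎
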